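\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\topic}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip}

\begin{document}

\title{Cutting Up Quantum Product Codes:\\ Bicycle Codes with Distance $N^{2/3-\eps}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{A Few Things First}

\begin{itemize}

\item \textbf{Result:} Scruby (arxiv:2507.11577) draws the lifted product as a 3D product of graphs, and explains why the puncturing proof of the hypergraph product distance breaks down in this picture. His discussion of asymptotic scaling therefore takes a distance of order (base size)$\times$(lift size) as a hypothesis. These notes give a distance proof that works in the 3D picture and comes within a small power of that value. For every $\eps>0$ it yields a \emph{translation-invariant, geometrically local} code on the $L\times L\times L$ torus with parameters
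\[
[\![\,2L^3,\ \geq 2L,\ \Omega(L^{2-\eps})\,]\!] \qquad (L \text{ a power of } 2),
\]
which is optimal in three dimensions up to the $\eps$. It also yields \emph{generalised bicycle codes of constant check weight} with length $N$ and distance $\Omega(N^{2/3-\eps})$.

\item \textbf{Outline:} Sections 2--5 each have a visualisation, which states the results and explains them in pictures, followed by a justification, which proves them. The main statement is Theorem~\ref{thm:main}. Sections 4 and 5 supply the algebraic and geometric halves of its proof.

\item \textbf{Earlier work:} The known lifted products that beat $\sqrt N$ use either a growing base graph (Panteleev and Kalachev, arxiv:2012.04068) or a non-abelian group (same authors, arxiv:2111.03654). Generalised bicycle codes have the smallest possible base graph and a cyclic group. For these, at constant weight, Wang and Pryadko (arxiv:2203.17216) obtained families with distance $\Omega(\sqrt N)$ and an upper bound $O(N^{1-1/D})$, with $D$ depending on the weight. They left open whether the exponent can exceed $1/2$. The upper bound has since been refined and extended (arxiv:2502.04995, 2605.19298), but I know of no improvement to the lower exponent.

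Local stabiliser codes in 3D obey $d=O(L^2)$ and $kd=O(L^3)$ (arxiv:0810.1983, 0909.5200). These bounds have been reached, or reached up to logarithms, by codes without translation invariance (arxiv:2303.06755, 2309.16104, 2309.16503). With translation invariance, Bravyi and Haah (arxiv:1105.4159) proved $d=\Omega(L^\gamma)$, for some $\gamma>1$, for Haah's cubic code. The best exponent I know of is $1.306$, due to Kalachev and Panteleev (\emph{Intelligent Systems. Theory and Applications} 24(4), 87--117, 2020).

\item \textbf{Disclaimer:} The codes used here are instances of Yoshida's fractal spin liquids (arxiv:1302.6248), and he suggested that such models might saturate the storage bound. My contribution is a way of choosing the polynomials, together with the distance proof. The choice is random, but it is made once and works for all sizes. The check weight is $2^{O(1/\eps)}$ with a large constant, so the result is purely asymptotic.

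\end{itemize}

\section{Lifted Product Codes}
Introduced in arxiv:2012.04068

\subsection{Visualisation}
Take $l$-lifts of two Tanner graphs whose base graphs have $m_i$ checks and $n_i$ bits. In Scruby's picture their product fills a cuboid of height $l$. Each $xz$-plane (blue) carries a copy of the first lifted graph and each $yz$-plane (red) carries a copy of the second.

\begin{center}
\begin{tikzpicture}[scale=0.8]
\draw (0,0) rectangle (4,2.4);
\draw (0,2.4) -- (1.6,3.6) -- (5.6,3.6) -- (4,2.4);
\draw (4,0) -- (5.6,1.2) -- (5.6,3.6);
\draw [blue,thick] (0.8,0.6) rectangle (4.8,3);
\draw [red,thick] (2,0) -- (3.6,1.2) -- (3.6,3.6) -- (2,2.4) -- cycle;
\node at (2,-0.4) {$x$};
\node at (5.1,0.3) {$y$};
\node at (-0.4,1.2) {$z$};
\end{tikzpicture}
\end{center}

The qubits form two blocks, $Q_1$ of size $n_1\times n_2\times l$ and $Q_2$ of size $m_1\times m_2\times l$. The edges $X$--$Q_1$ and $Z$--$Q_2$ run inside blue planes. The edges $X$--$Q_2$ and $Z$--$Q_1$ run inside red planes.

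\topic{Code distance}
The picture tells us what to aim for. The following is a routine use of the cleaning lemma.

\begin{proposition}\label{prop:plane}
If the checks commute and $k>0$, then some $xz$-plane supports a nontrivial logical operator, and so does some $yz$-plane. Hence $d\le l\max(m_i,n_i)$ for $i=1,2$.
\end{proposition}

So base graphs of size $n$ allow distance at most $nl$. We will nearly attain this for every $l\le n$.

\subsection{Justification}
The cleaning lemma for CSS codes (arxiv:0810.1983) says that if a set of qubits supports no nontrivial $Z$ logical, then every $X$ logical has a representative on the complementary set. So either $Q_1$ supports a nontrivial $Z$ logical or $Q_2$ supports a nontrivial $X$ logical. In both cases each check of the opposite type meets the relevant block within a single $xz$-plane. The restriction of the operator to any such plane therefore commutes with all checks, and at least one restriction is nontrivial. Exchanging $X$ and $Z$ gives the statement for $yz$-planes. \qed

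\section{Fractal Product Codes}
Introduced in arxiv:1302.6248, with the polynomial notation of arxiv:1204.1063

\subsection{Visualisation}
Fix $\alpha,\beta\in\F[z]$ of the same degree $s\geq1$, and put
\[
f=x+\alpha(z),\qquad g=y+\beta(z).
\]
Let $x,y,z$ be the unit shifts of an $L_x\times L_y\times L_z$ torus. Place two qubits on each site, so that $N=2L_xL_yL_z$, and take
\begin{equation}\label{eq:code}
H_X=(\,f\mid g\,),\qquad H_Z=(\,g^T\mid f^T\,).
\end{equation}
The checks commute because $fg=gf$, and they have weight at most $2s+4$.

The Tanner graph of $f$ on an $xz$-plane is an $L_z$-lift of a cycle with $L_x$ bits and $L_x$ checks, in which some edges are repeated. The same goes for $g$ on a $yz$-plane, and \eqref{eq:code} is the lifted product of the two. For these codes the cuboid of the previous section is physical space, and every edge in it is short.

\begin{theorem}\label{thm:main}
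For every $0<\eps\le1$ there are $\alpha,\beta\in\F[z]$ of degree $s=2^{O(1/\eps)}$ and a constant $C_\eps>0$ with the following property. For all $L_x,L_y,L_z\geq 1$, written in increasing order as $L_{(1)}\le L_{(2)}\le L_{(3)}$, the code \eqref{eq:code} has
\[
k\ \geq\ 2\lambda,\qquad d\ \geq\ C_\eps\,L_{(1)}^{1-\eps}\,L_{(2)},
\]
where $\lambda\geq1$ is the largest power of $2$ dividing all three side lengths.
\end{theorem}

Proposition~\ref{prop:plane} gives $d\le L_xL_z$ and $d\le L_yL_z$, and the slab argument of Bravyi and Terhal gives $d=O(sL_xL_y)$. The distance bound is therefore tight up to $O(L_{(1)}^\eps)$ for every shape of torus.

\topic{Asymptotic scaling}
Three shapes are of particular interest.

\begin{corollary}\label{cor:shapes}
For every $\eps>0$ there are families of the following kinds, each with constant check weight.
\begin{enumerate}
\item Lifted products with base size $n$, any cyclic lift size $l\le n$, and $\Omega(nl^{1-\eps})\le d\le nl$.
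\item Translation-invariant local codes in 3D with parameters $[\![2L^3,\geq2L,\Omega(L^{2-\eps})]\!]$ for $L=2^j$.
\item Generalised bicycle codes with $k\geq2$ and $d=\Omega(N^{2/3-\eps})$.
\end{enumerate}
\end{corollary}

\subsection{Justification}
For the corollary, take $(L_x,L_y,L_z)$ to be $(n,n,l)$, then $(L,L,L)$, then $(L-1,L,L+1)$ with $L$ even. In the last case the sides are pairwise coprime. The translation group is then cyclic, so $f$ and $g$ are circulant matrices of size $L(L^2-1)$, as required. The rest of this subsection prepares the proof of the theorem.

\topic{Cycles and stabilisers}
Let $R=\F[x^{\pm1},y^{\pm1},z^{\pm1}]$ describe the infinite lattice, and let $R_L=R/(x^{L_x}+1,\,y^{L_y}+1,\,z^{L_z}+1)$ describe the torus. On either, a $Z$ operator is a pair $c=(u,v)$ with syndrome $\partial c=fu+gv$. It is a \emph{cycle} if $\partial c=0$, and a \emph{stabiliser} if $c=(gh,fh)$ for some $h$. Two cycles are \emph{equivalent} if their sum is a stabiliser. Inverting all variables and swapping the two blocks exchanges the roles of $X$ and $Z$, so we only need to consider $Z$ operators.

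I draw the monomial $x^iy^jz^e$ at the point $(i,j,e/s)$ and measure distances in the $\ell_\infty$ metric. The torus then has sides $L_x$, $L_y$ and $L_z/s$. Both $f$ and $g$ are supported in $[0,1]^3$, so qubits sharing a check are at distance at most $1$. Call two points of the support of $c$ adjacent if their distance is at most $1$. The restriction of a cycle to a connected component of its support is again a cycle.

\topic{Encoded qubits}
Both $H_X$ and $H_Z$ have rank equal to the dimension of the ideal $(f,g)$ of $R_L$, so $k=2\dim R_L/(f,g)$. The polynomials we choose will satisfy $\alpha(1)=\beta(1)=1$. In $\F[z]/(z^\lambda+1)$ we then have $\alpha^\lambda=\alpha(z^\lambda)=1$, and likewise $\beta^\lambda=1$. So $x\mapsto\alpha$, $y\mapsto\beta$ defines a surjection from $R_L/(f,g)$ onto this ring, and $k\geq2\lambda$.

\topic{Local operators}
Let $K=\F(z)$, and define $\ev:R\to K$ by $\ev(q)=q(\alpha,\beta,z)$. Call $q$ \emph{neutral} if $\ev(q)=0$. Every syndrome on the infinite lattice is neutral, since $\ev(f)=\ev(g)=0$.

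\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] If $q\in R$ is neutral and lies in a cube of side $b$, then $q=\partial\kappa$ for some $\kappa$ such that $q$ and $\kappa$ lie in a common cube of side $3b$.
\item[(b)] Every cycle in $R^2$ is a stabiliser.
\item[(c)] Let $c$ be a cycle on the torus. Suppose that in two of the three directions its support projects into an arc shorter than the side of the torus minus $1$. Then $c$ is a stabiliser.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Translate so that $q$ is a polynomial supported in $[0,b]^3$. Apply the identity
\[
x^iy^j+\alpha^i\beta^j=f\,y^j\sum_{t<i}x^{i-1-t}\alpha^t+g\,\alpha^i\sum_{t<j}y^{j-1-t}\beta^t
\]
to each monomial of $q$. This gives $q+\ev(q)=fu+gv$. If $x$ and $y$ are given degree $s$ and $z$ degree $1$, then $u$ and $v$ are polynomials of degree at most $3sb$. They therefore lie in $[0,3b]^3$.

(b) The ring $R/(f)\cong\F[y^{\pm1},z^{\pm1},\alpha^{-1}]$ is a domain in which $g\ne0$. So $fu=gv$ forces $v=fh$, and then $u=gh$.

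(c) Let $\tau\in\{x,y,z\}$ be the remaining direction, and put $P=\tau^{L_\tau}+1$. Lift $c$ to $(u,v)\in R^2$, lifting each of the two arcs to an interval. The syndrome of the lift is too narrow to wrap around in those two directions, so $fu+gv=Pq$ for some $q\in R$. Since $\ev(P)\neq0$, $q$ is neutral. By (a) we have $q=\partial\kappa$. By (b), $(u,v)+P\kappa$ is a stabiliser, and it projects to $c$.
\end{proof}

\section{Neutral Clusters}
Terminology from arxiv:1105.4159

\subsection{Visualisation}
Tile space by \emph{$Q$-cells}, the cubes $Qa+[0,Q)^3$ with index $a\in\mathbb{Z}^3$. The no-strings rule of Haah (arxiv:1101.1962) concerns a neutral syndrome made of two small, distant blobs, and says that each blob is neutral by itself. We need a version for many blobs. It says that a neutral syndrome occupying $n$ cells falls apart into neutral clusters whose widths add up to $O(n)$ cells.

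\begin{center}
\begin{tikzpicture}[scale=0.3]
\draw [gray!40] (0,0) grid (26,9);
\foreach \p in {(2,2),(4,2),(2,4),(11,6),(12,6),(19,1),(21,2),(19,4),(22,4)}
  {\fill \p rectangle ++(1,1);}
\draw [thick,dashed] (1.5,1.5) rectangle (5.5,5.5);
\draw [thick,dashed] (10.5,5) rectangle (13.5,8);
\draw [thick,dashed] (18.5,0.5) rectangle (23.5,5.5);
\end{tikzpicture}
\end{center}

\begin{lemma}[Splitting]\label{lem:split}
For every integer $M\geq2$ there are $\alpha,\beta$ of degree $s=O(M^3\log M)$, with $\alpha(1)=\beta(1)=1$, such that the following holds whenever $Q$ is a power of $2$. Let $q\in R$ be neutral and supported on $n\le M$ $Q$-cells whose indices differ by at most $M$ in each coordinate. Then the support of $q$ can be partitioned so that $q=\sum_iq_i$, each $q_i$ is neutral and lies in a cube of side $b_i\geq1$, and
\[
\sum_i b_i\le 5nQ .
\]
\end{lemma}

What matters is that the bound is linear in $n$ and that the constant $5$ does not depend on $M$.

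To achieve this we take $\alpha$ and $\beta$ to be products of many random irreducible polynomials. Deleting one factor barely changes the code, so the relevant space of neutral configurations cannot depend on that factor. This holds for every factor at once, and it forces the space to be defined over $\F$. Its geometry can then be read off from the degrees of some monomials. Finally, squaring is linear in characteristic $2$, and this carries the statement from one scale to all others. That self-similarity is the one exploited by Haah and Yoshida.

In geometric language we are restricting monomial syzygy bundles to a random rational curve. The stability of such bundles was studied by Brenner (arxiv:math/0311333), and restriction in positive characteristic by Langer (\emph{Math. Res. Lett.} 17, 2010). These are the closest ideas I know of, but the proof below does not rely on them.

\subsection{Justification}
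For $a\in\{0,\dots,M\}^3$ put $\mu_a=\alpha^{a_1}\beta^{a_2}z^{sa_3}$. We first prove a statement about polynomials in one variable.

\begin{lemma}\label{lem:poly}
There are $\alpha,\beta$ of degree $s=O(M^3\log M)$, with $\alpha(1)=\beta(1)=1$, such that every $S\subseteq\{0,\dots,M\}^3$ with $|S|\le M$ has a partition into parts $S_i$ with these two properties.
\begin{enumerate}
\item[(i)] The $\ell_\infty$-diameter of $S_i$ is at most $4|S_i|$.
\item[(ii)] If $\sum_{a\in S}p_a\mu_a=0$ with $p_a\in\F[z]$ of degree at most $3s$, then $\sum_{a\in S_i}p_a\mu_a=0$ for every $i$.
\end{enumerate}
\end{lemma}

\topic{Heights}
Fix a nonempty $S$. Call $w\in K^S$ \emph{integral} if $w_a=p_a\mu_a$ with all $p_a\in\F[z]$, and define its degree to be $\max_a\deg p_a$. Let
\[
V=\Big\{w\in K^S:\sum_aw_a=0\Big\},\qquad W(t)=\operatorname{span}_K\{w\in V\text{ integral of degree}\le t\}.
\]
A subspace $U\subseteq K^S$ of dimension $\rho\geq1$ has Pl\"ucker coordinates $\pi_I$, indexed by the $\rho$-element subsets $I\subseteq S$. These are the maximal minors of a basis, and they are defined up to a common factor. Put $\mu_I=\prod_{a\in I}\mu_a$ and define
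\[
h(U)=-\sum_v\deg(v)\,\min_{I:\,\pi_I\ne0}\ord_v(\pi_I/\mu_I).
\]
Here $v$ runs over the irreducible polynomials and over $\infty$, with $\ord_\infty=-\deg$ and $\deg(\infty)=1$. The common factor does not matter, because of the product formula $\sum_v\deg(v)\ord_v(r)=0$ for $r\in K^\times$. When all $P_I=\pi_I/\mu_I$ are polynomials, $h(U)=\max_I\deg P_I-\deg\gcd_IP_I$.

We need three facts. The first two are the standard theory of minimal bases (Forney, \emph{SIAM J. Control} 13, 1975).
\begin{enumerate}
\item[(H1)] The degrees of any integral basis of $U$ sum to at least $h(U)$. Indeed, their sum bounds the degree of each minor $P_I$.

\item[(H2)] Some integral basis attains equality. To see this, take an $\F[z]$-basis of the module of integral vectors in $U$ with the least sum of degrees. In the coordinates $p_a$ this module is saturated in $\F[z]^S$, so the $P_I$ are coprime. The leading coefficient vectors are independent, since otherwise one degree could be lowered. So some $P_I$ has degree equal to the sum.

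\item[(H3)] Call $U$ \emph{constant} if it is spanned by vectors in $\F^S$. We may then take $\pi_I\in\{0,1\}$, and
\[
h(U)=\deg\lcm\{\mu_I:\pi_I\neq0\}-\min\{\deg\mu_I:\pi_I\neq0\}.
\]
\end{enumerate}
Call an irreducible polynomial $\phi$ \emph{ordinary} for $U$ if all nonzero $\pi_I$ have the same order at $\phi$.

\topic{Step 1: Choosing the polynomials}
Let $m=2M^2$, let $\delta\geq2$, and put $s=m\delta$. Draw $\phi_1,\dots,\phi_{2m}$ independently and uniformly from the irreducible polynomials of degree $\delta$, of which there are at least $2^\delta/(2\delta)$. Set
\[
\alpha=\phi_1\cdots\phi_m,\qquad\beta=\phi_{m+1}\cdots\phi_{2m}.
\]
Since $\delta\geq2$ we have $\phi_i(0)=\phi_i(1)=1$, and so $\alpha(1)=\beta(1)=1$. Put $t_j=3s+2M\delta j$ for $0\le j\le M$, so that $t_0=3s$ and $t_M=4s$. We show that for a suitable $\delta=O(M\log M)$ the following holds with probability at least $1/2$.

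\begin{quote}
$(*)$ The $\phi_i$ are distinct. Moreover, for every $S$ and every $j<M$ with $W(t_j)=W(t_{j+1})\neq0$, every $\phi_i$ is ordinary for $W(t_j)$.
\end{quote}

Fix $i$. Define $\mu'_a$ and $W'(t)$ like $\mu_a$ and $W(t)$, but with $\phi_i$ replaced by $1$. Then $\mu_a=\phi_i^{e_a}\mu_a'$ with $0\le e_a\le M$. The identities
\[
p_a\mu_a=(p_a\phi_i^{e_a})\mu_a',\qquad \phi_i^M\,p_a\mu_a'=(p_a\phi_i^{M-e_a})\mu_a
\]
show that
\begin{equation}\label{eq:sandwich}
W(t_j)\subseteq W'(t_j+M\delta)\subseteq W(t_{j+1}).
\end{equation}
If the outer spaces agree then they equal the middle one, which does not depend on $\phi_i$.

Now condition on all factors other than $\phi_i$. For each $S$ and $j$ with $W'(t_j+M\delta)\ne0$, choose a basis of this space from its defining vectors. The Pl\"ucker coordinates are then $P_I\mu_I'$, where the $P_I$ are polynomials of degree at most $4sM$. Suppose that $\phi_i$ differs from the other factors and divides no nonzero $P_I$. Then every nonzero coordinate has order $0$ at $\phi_i$, so $\phi_i$ is ordinary.

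There are at most $(M+1)^{3M}$ choices of $S$, $M$ choices of $j$ and $2^M$ choices of $I$. Each nonzero $P_I$ has at most $4mM$ irreducible factors of degree $\delta$. So at most
\[
F=2m+4mM^2\,2^M(M+1)^{3M}
\]
values of $\phi_i$ are excluded. By a union bound over $i$, property $(*)$ fails with probability at most $4mF\delta/2^\delta$. Since $F$ does not depend on $\delta$, this is at most $1/2$ for some $\delta=O(M\log M)$. Fix a choice satisfying $(*)$.

\topic{Step 2: The space of relations is constant}
Fix $S$. The $M+1$ nested spaces $W(t_j)$ have dimensions between $0$ and $\dim V\le M-1$. So $W:=W(t_j)=W(t_{j+1})$ for some $j<M$. This space contains every relation appearing in (ii). If $W=0$ we partition $S$ into singletons and are done. Assume then that $\rho=\dim W\geq1$, and let $\pi_I$ be the Pl\"ucker coordinates of $W$.

Let $\mathcal I_0$ be the set of those $I$ for which $\pi_I$ is nonzero and has the least order at $z=0$. Take the basis of $W$ whose restriction to some $I_0\in\mathcal I_0$ is the identity matrix. Its maximal minors are the ratios $\pi_I/\pi_{I_0}$, and each of its entries is $0$ or one of these ratios. So the entries are regular at $z=0$. Setting $z=0$ gives a basis of a constant subspace $W_0\subseteq V$ of dimension $\rho$. The Pl\"ucker coordinates of $W_0$ are $1$ on $\mathcal I_0$ and $0$ elsewhere.

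Choose $I_*\in\mathcal I_0$ with $\deg\mu_{I_*}$ least. For every $v$ we have
\begin{equation}\label{eq:places}
\min_{I:\,\pi_I\neq0}\ord_v(\pi_I/\mu_I)\ \le\ \ord_v(\pi_{I_*})+\min_{I\in\mathcal I_0}\ord_v(1/\mu_I).
\end{equation}
There are two cases.
\begin{itemize}
\item If $v=z$ or $v=\phi_i$, then $\ord_v\pi_I$ is the same for all $I\in\mathcal I_0$, by the definition of $\mathcal I_0$ or by $(*)$ respectively. Restricting the minimum on the left to $\mathcal I_0$ gives \eqref{eq:places}.
\item At every other $v$, including $\infty$, the minimum on the right is attained at $I_*$. Taking $I=I_*$ on the left gives \eqref{eq:places}.
\end{itemize}
Multiply \eqref{eq:places} by $-\deg(v)$ and sum over $v$. The product formula gives $h(W)\geq h(W_0)$.

For $1\le r\le\rho$ let $d_r$ be the least $t$ with $\dim W(t)\geq r$, so that $d_r\le t_j$. Choosing vectors greedily gives an integral basis of $W$ with degrees at most $d_1,\dots,d_\rho$. Hence $h(W)\le\sum_rd_r$ by (H1). By (H2), $W_0$ has an integral basis with degrees $d_1'\le\dots\le d_\rho'$ such that
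\[
\sum_rd_r'=h(W_0)\le h(W)\le\sum_rd_r .
\]
These are independent vectors of $V$, so $d_r'\geq d_r$ for each $r$. It follows that $d_r'=d_r\le t_j$ for all $r$, and so $W_0\subseteq W(t_j)=W$. The dimensions agree, so $W=W_0$ is constant.

\topic{Step 3: The partition}
The sets $I$ with $\pi_I\neq0$ are the bases of a matroid on $S$. Let the $S_i$ be its connected components. We use two standard facts (Oxley, \emph{Matroid Theory}, Chapter 4): rank is additive over components, and any two distinct elements of a component lie in a common circuit.

Let $W_i$ be the coordinate projection of $W$ onto $S_i$. Additivity of rank says that $W=\bigoplus_iW_i$. In particular $W_i\subseteq V$, which proves (ii).

For (i), let $a\neq a'$ lie in $S_i$. Take a circuit containing both, delete $a'$, and extend the result to a basis $I$ of $S_i$. Exchanging $a$ for $a'$ in $I$ gives another basis $I'$. The space $W_i$ is constant, and $\alpha,\beta,z^s$ are pairwise coprime of degree $s$. Keeping only $I$ and $I'$ in (H3) therefore gives
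\[
h(W_i)\ \geq\ \deg\lcm(\mu_a,\mu_{a'})-\min(\deg\mu_a,\deg\mu_{a'})\ \geq\ s\,\|a-a'\|_\infty .
\]
On the other hand, $W_i$ is spanned by projections of integral vectors of degree at most $4s$. So $h(W_i)\le4s|S_i|$ by (H1). This proves (i), and with it Lemma~\ref{lem:poly}. \qed

\topic{Step 4: All scales}
We now prove Lemma~\ref{lem:split}. After a translation, the indices of the occupied cells form a set $S\subseteq\{0,\dots,M\}^3$ of size $n$. Write
\[
q=\sum_{a\in S}x^{Qa_1}y^{Qa_2}z^{sQa_3}\,q^{(a)},
\]
with each $q^{(a)}$ supported in $[0,Q)^3$. Then $\ev(q^{(a)})$ is a polynomial of degree less than $3sQ$. Since $p(z^Q)=p(z)^Q$ over $\F$, sorting its exponents modulo $Q$ gives
\[
\ev(q^{(a)})=\sum_{e=0}^{Q-1}z^e\,p_{a,e}^{\,Q},\qquad\deg p_{a,e}<3s .
\]
Therefore
\[
0=\ev(q)=\sum_{e=0}^{Q-1}z^e\Big(\sum_{a\in S}p_{a,e}\,\mu_a\Big)^{Q}.
\]
Different values of $e$ contribute exponents in different classes modulo $Q$, so each inner sum vanishes. By Lemma~\ref{lem:poly} each inner sum still vanishes when restricted to $S_i$, and the partition is the same for all $e$. So the restriction $q_i$ of $q$ to the cells of $S_i$ is neutral. It lies in a cube of side $(4|S_i|+1)Q$, and we take $b_i=5|S_i|Q$. \qed

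\section{Cutting and Capping}

\subsection{Visualisation}
Suppose a cycle is covered by cubes of side $Q$. Cut the torus with a randomly placed grid into blocks of side about $MQ$. Only about one cube in $M$ is hit by a cut.

The part of the cycle inside a block has a neutral syndrome, located where the cuts hit. If the block has far fewer than $M$ hits, the splitting lemma breaks this syndrome into small neutral clusters. We can close each cluster with a small cap. The capped piece is a stabiliser, so we may remove it and keep only the caps. The caps are too small to connect across a block, so they too can be removed, except near blocks with many hits.

\begin{center}
\begin{tikzpicture}[scale=0.75]
\foreach \o in {0,5.5,11}
  {\draw [gray] (\o,0) rectangle (\o+4,4);
   \draw [gray] (\o+2,0) -- (\o+2,4);
   \draw [gray] (\o,2) -- (\o+4,2);
   \fill [gray, opacity=0.5] (\o+2,2) rectangle (\o+4,4);}
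\draw [red,very thick] (0,1) -- (3,1) -- (3,3) -- (0,3);
\draw [red,very thick] (1,0) -- (1,1);
\draw [->] (4.3,2) -- (5.2,2);
\draw [red,very thick] (8.5,2) -- (8.5,3) -- (7.5,3);
\foreach \p in {(5.5,1),(5.5,3),(6.5,0),(7.5,1),(7.5,3),(8.5,2)}
  {\fill [red] \p circle (4pt);}
\draw [->] (9.8,2) -- (10.7,2);
\draw [red,very thick] (14,2) -- (14,3) -- (13,3);
\fill [red] (14,2) circle (4pt);
\fill [red] (13,3) circle (4pt);
\end{tikzpicture}
\end{center}

In this sketch the grey block is the only one with many hits. We gain one factor of $M$ from the random cut, and a second because a surviving block must have about $M$ hits. The random cut is borrowed from the Federer--Fleming deformation theorem, and the scale-by-scale scheme is in the spirit of Bravyi and Haah.

Write $\nu_Q(c)$ for the least number of closed axis-parallel cubes of side $Q$ that cover the support of $c$ on the torus.

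\begin{lemma}[Coarsening]\label{lem:rg}
Let $M\geq2^{25}$ and $Q$ be powers of $2$, and take $\alpha,\beta$ from Lemma~\ref{lem:split}. If every side of the torus is at least $MQ$, then each cycle $c$ is equivalent to a cycle $c'$ with
\[
\nu_{MQ}(c')\le 2^{25}M^{-2}\,\nu_Q(c).
\]
\end{lemma}

The loss $2^{25}$ does not depend on $M$. For large $M$, repeating the lemma shows that a nontrivial cycle must be almost two-dimensional.

\subsection{Justification}
Put $\Lambda=MQ$ and $\eta=2^{-17}$, and fix a cover of $c$ by $\nu=\nu_Q(c)$ cubes of side $Q$.

\topic{Cutting}
Divide a side of length $\ell$ into $\lceil2\ell/\Lambda\rceil$ equal half-open arcs. Since $\ell\geq\Lambda$, their length lies in $[\Lambda/3,\Lambda/2]$. Do this in each direction, with a uniformly random offset, to partition the torus into blocks.

Say that a covering cube is \emph{hit} if it is within distance $1$ of a cutting plane. This has probability at most $3(Q+2)/(\Lambda/3)\le27/M$, so we can fix offsets for which at most $27\nu/M$ cubes are hit. Let $n_B$ be the number of hit cubes that meet the block $B$. Call $B$ \emph{good} if $n_B\le\eta M$, and \emph{bad} otherwise. Each cube meets at most $8$ blocks, so
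\begin{equation}\label{eq:bad}
\#\{\text{bad blocks}\}\le\frac{8\cdot27\,\nu/M}{\eta M}\le\frac{2^{25}\nu}{M^2}.
\end{equation}

\topic{Capping}
Let $c_B$ be the restriction of $c$ to a good block $B$, and lift it, together with $B$, to the infinite lattice. The syndrome $q$ of the lift is neutral. It lies in a cube of side $\Lambda/2+1$, which projects injectively to the torus.

Since $\partial c=0$, a check violated by $c_B$ touches one qubit of $c$ inside $B$ and another outside. The inside qubit is then within distance $1$ of a cutting plane, and so lies in a hit cube. Thus $q$ is covered by $n_B$ cubes of side $Q+1\le2Q$. It therefore occupies at most $27n_B\le M$ $Q$-cells, and their indices differ by at most $M/2+2\le M$.

Lemma~\ref{lem:split} writes $q=\sum_iq_i$, with $q_i$ neutral and in a cube of side $b_i\geq 1$, where
\begin{equation}\label{eq:caps}
\sum_ib_i\le135\,n_BQ\le135\,\eta\Lambda .
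\end{equation}
We discard any zero terms. By Lemma~\ref{lem:local}(a), $q_i=\partial\kappa_{B,i}$ for some operator $\kappa_{B,i}$ lying in a \emph{cap cube} of side $3b_i$. This cube contains the support of $q_i$, so it is within distance $1$ of $B$. By Lemma~\ref{lem:local}(b), $c_B+\sum_i\kappa_{B,i}$ is a stabiliser. Projecting back to the torus, we find that $c$ is equivalent to
\[
c_1=\sum_{B\text{ bad}}c_B+\sum_{B\text{ good}}\sum_i\kappa_{B,i}.
\]

\topic{Removing the caps}
Consider a path of adjacent points that starts at $p$ and has all its points in cap cubes. I claim that it stays at distance less than $\Lambda/20$ from $p$.

Suppose not, and stop the path when it first reaches that distance. By \eqref{eq:caps}, each cap cube it visits belongs to a block whose distance from $p$ is at most $\Lambda/20+2+405\eta\Lambda<\Lambda/6$. There are at most $8$ such blocks. The distance from $p$ changes by at most $1$ in each step, and varies by at most $3b_i$ over a cap cube. Summing over the visited cubes gives
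\[
\Lambda/20\le\sum(3b_i+1)\le8\cdot4\cdot135\,\eta\Lambda=4320\,\eta\Lambda<\Lambda/20,
\]
a contradiction.

Every point of $c_1$ outside the bad blocks lies in a cap cube. So a component of $c_1$ that avoids the bad blocks lies in a cube of side $\Lambda/10$, and it is a stabiliser by Lemma~\ref{lem:local}(c). Delete all such components, and call the result $c'$.

From any point of $c'$, follow a path in its component until it first enters a bad block. The claim shows that the starting point is within $\Lambda/20+1$ of that block. This neighbourhood of a block fits inside a cube of side $\Lambda$. So $\nu_\Lambda(c')$ is at most the number of bad blocks, and \eqref{eq:bad} proves Lemma~\ref{lem:rg}. \qed

\topic{Code distance}
We can now finish the proof of Theorem~\ref{thm:main}. Take $M=2^{\lceil25/\eps\rceil}$, so that $2^{25}M^{-2}\le M^{-(2-\eps)}$. Take $\alpha,\beta$ from Lemma~\ref{lem:split}. Then $s=2^{O(1/\eps)}$, and the bound on $k$ was shown in Section 3.

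Let $\ell_{(1)}\le\ell_{(2)}\le\ell_{(3)}$ be the side lengths $L_x,L_y,L_z/s$ in increasing order, so that $\ell_{(i)}\geq L_{(i)}/s$. Let $Q=M^j$ be the largest power of $M$ not exceeding $\max(1,\ell_{(1)})$. In particular $Q>\ell_{(1)}/M$.

Let $c$ be a cycle of weight $d$ that is not a stabiliser. Clearly $\nu_1(c)\le d$. Applying Lemma~\ref{lem:rg} $j$ times gives an equivalent cycle $c'$ with
\[
\nu:=\nu_Q(c')\le d\,Q^{-(2-\eps)} .
\]
Some component of $c'$ is not a stabiliser. Project the covering cubes that meet this component onto one of the axes, and extend each resulting arc by $1/2$ at both ends. The union is connected and has length at most $(Q+1)\nu$. If $(Q+1)\nu<\ell_{(2)}$, then the component satisfies the hypothesis of Lemma~\ref{lem:local}(c) in the two longest directions, which is impossible. Hence $2Q\nu\geq\ell_{(2)}$, and
\[
d\ \geq\ \nu\,Q^{2-\eps}\ \geq\ \tfrac12\,Q^{1-\eps}\ell_{(2)}\ \geq\ \frac{1}{2Ms^2}\,L_{(1)}^{1-\eps}L_{(2)} .
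\]
This proves Theorem~\ref{thm:main}. \qed

\section{Further generalisations}

The exponent $2/3$ is the best possible for codes local in three dimensions. Bicycle codes of constant weight can also arise from lattices of higher dimension, and there the known upper bounds leave room for distance $N^{1-\eps}$. The argument above does not reach this. Cutting accounts for one dimension of a logical operator and the splitting lemma for one more, whatever the dimension of the lattice. To go further one would need a splitting lemma that controls neutral syndromes of small area, where ours controls those of small total length.

The weights are also far from practical. The proof gives the exponent $2-O(1/\log w)$ at check weight $w$, and it says nothing about Haah's cubic code or other low-weight examples. However, the only property of $\alpha$ and $\beta$ that the distance proof uses is Lemma~\ref{lem:poly}, which is a finite statement independent of the size of the torus. Any pair of polynomials shown to satisfy it for a large enough $M$ would come with a distance bound at every size.

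\end{document}
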